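# Finite-volume hyperbolic Coxeter polytopes have dimension at most 48

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge 49$ no discrete group generated by reflections acts on $\mathbb H^n$ with finite covolume. The best previous bound on the dimension was $57$. The proof studies the covering of a cusp cross-section by balls. All its computations can be done by hand.

## 1. Introduction

Classifications of hyperbolic Coxeter polytopes with few facets, such as Tumarkin's [T], are special cases of the central question of the subject: in which dimensions do hyperbolic Coxeter polytopes exist?

Compact examples are known for $n\le 8$ [Bu]. Examples of finite volume are known for $n\le 19$ [KV] and for $n=21$ [B2]. Vinberg [V1] proved that compact ones require $n\le 29$, and Kolpakov [K1] has recently obtained $n\le 17$. For finite volume the known bounds are:

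- $n\le 995$, by Prokhorov [P] and Khovanskii [Kh] in 1986;
- $n\le 81$, by Guo and Zheng [GZ] in 2026;
- $n\le 57$, by Kolpakov [K1] in 2026, using computer-verified linear programming certificates.

All three rest on weighted counts of low-dimensional faces. We use a different approach.

**Theorem.** *If $\mathbb H^n$ contains a Coxeter polytope of finite volume, then $n\le 48$.*

No arithmeticity is assumed. The theorem follows from the next two propositions, in which $P\subset\mathbb H^n$ is a Coxeter polytope of finite volume and $n\ge 49$.

**Proposition A.** *Fix an interior point of $P$, and take a facet whose hyperplane is farthest from it. This facet has no ideal vertex, so it is compact.*

**Proposition B.** *No facet of $P$ is compact.*

The main new idea is in Proposition A. Seen from an ideal vertex, the facets not passing through it are balls that cover a product of Euclidean simplices. The centre of a ball of radius $r$ either lies on a given wall or is at distance at least $r/2$ from it. We use $27$ dimensions to construct a point that no large ball of this kind can cover. We use $16$ further dimensions to move the point so far away that a small ball covering it would be farther than the farthest facet. Five more dimensions are lost in dividing the simplices between these two tasks.

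Choosing a farthest facet is Nikulin's idea [N]; it is also used in [K2]. The estimates in Section 3 were suggested by the role of the Freudenthal–de Vries strange formula in Borcherds's work on the Leech lattice [B1]. Section 5 uses the farthest-vertex framework of [K1], but none of that paper's results.

The theorem does not determine the largest dimension, which lies between $21$ and $48$. It does not improve the bound for compact polytopes.

## 2. Preliminaries

The polytope $P$ has finitely many facets. Let $e_a\in\mathbb R^{n,1}$ be their outward unit normals, and put $c_{ab}=-(e_a,e_b)$. The Coxeter condition gives
$$c_{ab}=0\quad\text{or}\quad c_{ab}\ge \tfrac12\qquad(a\ne b).\tag{1}$$
We identify facets with nodes of the Coxeter diagram. An edge is *simple* if its label is $3$. We use the following standard facts [V2].

- Faces of codimension $j$ correspond to elliptic subdiagrams with $j$ nodes. Faces are acute-angled. In an acute-angled polytope, the hyperplanes of non-adjacent facets do not meet.
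- A minimal non-elliptic subdiagram is either a connected affine diagram or a Lannér diagram. A Lannér diagram has at most five nodes.
- The horospherical cross-section at an ideal vertex is an orthogonal product of Euclidean Coxeter simplices.
- The inverse of an elliptic Gram matrix has nonnegative entries.

Section 5 also uses two published theorems.

**Vinberg's theorem** [V1]. *A compact hyperbolic Coxeter polytope has dimension at most $29$.*

**The face theorem** (Borcherds [B3], Allcock [A]). *The face of a Coxeter polytope corresponding to an elliptic subdiagram with no component of type $A_k$ or $D_5$ is a Coxeter polytope.*

## 3. Euclidean Coxeter simplices

Let $\Delta$ be a Euclidean Coxeter simplex of dimension $k\ge1$, and let $s_i$ denote distance to its $i$-th wall. Call $z\in\Delta$ **$r$-admissible** if each $s_i(z)$ is either $0$ or at least $r/2$.

We allow one wall $o$ of $\Delta$ to be *marked*. Define an effective dimension $k'$, and a function $\Phi$ of three points and a radius, by
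$$\begin{aligned}
&\text{unmarked:}&& k'=k,&&\Phi=|x-z|^2+|y-z|^2;\\
&\text{marked:}&& k'=\max(k-2,0),&&\Phi=|x-z|^2+|y-z|^2-2r\,s_o(x)+2r^2 .
\end{aligned}$$

**Lemma 1.** *There is a number $r_\Delta>0$ with the following property. For every $x\in\Delta$ and $u\in[0,k']$ there is $y\in\Delta$ such that, for all $r>0$ and all $r$-admissible $z$:*

1. *$\Phi\ge0$.*
2. *If $r>r_\Delta$, then $|y-z|^2\ge ur^2/27$.*
3. *If $r\le r_\Delta$, then $\Phi\ge (k'-u-3)r^2/4$. If also $u=0$, then $\Phi\ge k'r^2/4$.*

The proof occupies the rest of this section.

### 3.1. Reduction to numerical data

We always have $|x-z|^2+|y-z|^2\ge\frac12|x-y|^2$. In the marked case we will choose $y$ on the wall $o$. Let $\bar x$ be the projection of $x$ to that wall, and put $\bar x=x$ in the unmarked case. Since $\frac12D^2-2rD+2r^2\ge0$ for every $D$, in both cases
$$\Phi\ge\tfrac12|\bar x-y|^2.\tag{2}$$
This proves part 1. It also settles marked simplices with $k\le2$.

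Suppose $\Delta$ is an unmarked interval, and let $r_\Delta$ be its length.

- If $u>0$, take $y$ to be the midpoint. For $r>r_\Delta$ an admissible $z$ is an endpoint and $r_\Delta\ge r/2$, so $|y-z|\ge r/4$.
- If $u=0$, take $y$ to be an endpoint farthest from $x$. For $r\le r_\Delta$, either $z=y$ and $|x-z|\ge r/2$, or $|y-z|\ge r/2$.

This settles intervals.

In the remaining cases, let $\Delta^*$ be $\Delta$ if it is unmarked, and the marked facet otherwise. Let $R$ be the radius of the smallest ball containing $\Delta^*$.

Let $J$ be the set of walls through $z$, with Gram matrix $G_J$. Write $\delta(c,z)$ for the distance from a point $c\in\Delta$ to their intersection. Then
$$|c-z|^2\ge\delta(c,z)^2=s_J(c)^{T}G_J^{-1}s_J(c),$$
and the right side is nondecreasing in each $s_i(c)$.

**It suffices to find $c\in\Delta^*$ and numbers $\mu,U$ such that**
$$\delta(c,z)^2\ge Ur^2/27\quad\text{for all $r>1/\mu$ and all $r$-admissible $z$},\tag{3}$$
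$$U\ge k',\qquad V:=2\mu^2R^2\ge k'\max\Bigl(1,\frac{k'-3}{3}\Bigr).\tag{4}$$

Indeed, put $r_\Delta=1/\mu$ and $\theta=\sqrt{u/U}$. Choose a vertex $p$ of $\Delta^*$ so that the point $y=\theta c+(1-\theta)p$ satisfies $|\bar x-y|\ge(1-\theta)R$. Since $s_i(y)\ge\theta s_i(c)$, inequality (3) gives part 2.

For $r\le r_\Delta$, inequality (2) gives $\Phi\ge(1-\theta)^2Vr^2/4$. Part 3 follows, because $V\ge k'$ and
$$u+(1-\theta)^2V=\theta^2U+(1-\theta)^2V\ge\frac{UV}{U+V}\ge k'-3.$$

To prove (3), we attach to $z$ a *level* $m\le1/r$ and show that $27m^2\delta(c,z)^2\ge U$ whenever $m<\mu$. Two observations will help.

*Projection.* In the marked case we choose $c_0\in\Delta$ and let $c$ be its projection to $o$. Then $s_i(c)\ge s_i(c_0)$ for $i\ne o$, and
$$\delta(c,z)^2\ge\delta(c_0,z)^2-s_o(c_0)^2.\tag{5}$$
This follows from Pythagoras if $o\in J$, and from monotonicity otherwise. In the unmarked case we take $c=c_0$.

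*Subarrangements.* On $\Delta$, the distance to any mirror of its reflection group is a combination of the $s_i$ whose nonzero coefficients are at least $1$. So if $\Delta\subset\Delta'$, where $\Delta'$ is an alcove of a reflection subarrangement, points admissible for $\Delta$ are admissible for $\Delta'$. Also, $\delta$ computed in $\Delta$ is at least $\delta$ computed in $\Delta'$. We may place $\Delta$ so that it contains any prescribed point of $\Delta'$.

We use the standard inclusions of $\tilde D_k$ in $\tilde B_k$ and $\tilde C_k$ (with $\tilde D_3=\tilde A_3$), of $\tilde D_4$ in $\tilde F_4$, and of $\tilde A_8$ in $\tilde E_8$.

We scale each simply laced arrangement so that adjacent parallel mirrors are at distance $1/2$. Thus we use the usual root coordinates with squared lengths halved. Types $\tilde B,\tilde C,\tilde F$ with $k\ge3$ are scaled by their $\tilde D$ subarrangement.

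### 3.2. Type $\tilde A_k$

Put $h=k+1$. The mirrors are $x_i-x_j\in\mathbb Z$. Let $c_0$ be the incentre. Its $h$ coordinates are equally spaced modulo $1$, and $s_i(c_0)=1/(2h)$.

Modulo $1$, any two coordinates of an admissible $z$ are equal or at least $r$ apart. They therefore fall into $m\le1/r$ classes, of sizes $n_1,\dots,n_m$.

Let $z'$ lie on all mirrors through $z$. Within one class, the numbers $(c_0-z')_i$ are pairwise at least $1/h$ apart. For a class of size $q$, the sum of their squares is thus at least $(q^3-q)/(12h^2)$. Hence
$$\delta(c_0,z)^2\ge\frac1{24h^2}\sum_t(n_t^3-n_t).\tag{6}$$

Put $s=h/m$. If $s\ge11/5$, the mean of $n_t^3-n_t$ is at least $\frac89s^3$. For $s\ge3$ this follows from convexity. For $11/5\le s\le3$, use the inequality $q^3-q\ge18q-30$ for positive integers $q$, together with $18s-30\ge\frac89s^3$. Therefore
$$27m^2\delta(c_0,z)^2\ge h\qquad\text{for }m\le5h/11.$$
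In the marked case, (5) costs at most $27m^2/(4h^2)<2$.

For four small values of $h$ we use the exact minima, attained at the most nearly equal partitions.

| $h$ | least value of $m^2\sum(n_t^3-n_t)$ for $m=1,2,\dots$ |
|---|---|
| 4 | 60, 48, 54 |
| 5 | 120, 120, 108 |
| 6 | 210, 192, 162 |
| 9 | 720, 720, 648, 672, 600, 648, 588 |

The row $h=4$ also serves for $\tilde B_3$ and $\tilde C_3$. Their additional walls are symmetry planes of the $\tilde A_3$ alcove and so contain $c_0$. Thus $s_o(c_0)\le1/8$ for them too. The row $h=9$ serves for unmarked $\tilde E_8$.

### 3.3. Types $\tilde B_k,\tilde C_k,\tilde D_k$

These simplices contain the simplex $0\le x_1\le\dots\le x_k\le\frac12$. After a diagram symmetry, we may assume that a marked wall is a wall of this smaller simplex.

For $k\ge5$ take $c_0=(1,3,\dots,2k-1)/(4k)$. Then $s_o(c_0)\le1/(4k)$, and the $h=2k$ numbers $\pm(c_0)_i$ are equally spaced modulo $1$.

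Group the $2k$ numbers $\pm z_i$ into classes by their values modulo $1$, with one exception. If $z_i$ and $-z_i$ are less than $r$ apart and share their values with no $\pm z_j$, $j\ne i$, make them one *special* class of size two. The mirrors include $x_i\pm x_j\in\mathbb Z$, so distinct classes are at least $r$ apart. There are therefore $m\le1/r$ classes.

The argument for (6) applies to every nonspecial class. Each coordinate is now counted twice, so
$$\delta(c_0,z)^2\ge\frac1{48h^2}\sum_t\varphi(n_t),$$
where $\varphi(1)=\varphi(2)=0$ and $\varphi(q)=q^3-q$ for $q\ge3$. The piecewise linear extension of $\varphi$ is convex, and it is at least $\frac89s^3$ for $s\ge3$. Hence
$$27m^2\delta(c_0,z)^2\ge k\qquad\text{for }m\le2k/3.$$
In the marked case, (5) costs at most $3/4$.

### 3.4. The remaining types

For a simply laced simplex, $\sum m_is_i=\frac12$, where the $m_i$ are the coefficients of the null root. We take $m=\sum_{i\notin J}m_i$ as the level. Admissibility gives $m\le1/r$.

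Define $c_0$ by $s_i(c_0)=\kappa_i/(2H)$, where $H=\sum m_i\kappa_i$. Then
$$\delta(c_0,z)^2=\frac{Q_J}{4H^2},\qquad Q_J=\kappa_J^TG_J^{-1}\kappa_J.$$
We take $\kappa_i=1$, except possibly $\kappa=0$ at the branch node. In the marked case, (5) replaces $Q_J$ by at least $Q_J-1$.

The number $Q_J$ is additive over components. When all $\kappa_i=1$, it equals $q(q+1)(q+2)/6$ for $A_q$ and $q(q-1)(2q-1)/3$ for $D_q$. It equals $156,399,1240$ for $E_6,E_7,E_8$. Deleting each set of nodes of total coefficient $m$ gives the following minima.

| diagram | $\kappa$ at branch | $H$ | least $Q_J$ for $m=1,2,\dots$ | used when |
|---|---|---|---|---|
| $\tilde D_4$ | 0 | 4 | 12, 4, 4/3 | unmarked |
| $\tilde D_4$ | 1 | 6 | 28, 4, 3 | marked |
| $\tilde E_6$ | 0 | 9 | 84, 21, 57/5 | both |
| $\tilde E_7$ | 1 | 18 | 399, 84, 39, 21 | both |
| $\tilde E_8$ | 1 | 30 | 1240, 280, 120, 70, 40, 30 | marked |

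In the last three rows the minimizing diagrams are:

- $E_6,\ A_5A_1,\ A_4A_1$;
- $E_7,\ A_7,\ A_5A_2,\ A_3^2A_1$;
- $E_8,\ D_8,\ A_8,\ D_5A_3,\ A_4^2,\ A_4A_3$.

The $\tilde D_4$ rows also serve for $\tilde B_4,\tilde C_4,\tilde F_4$. Their additional walls contain the incentre of the $\tilde D_4$ alcove.

The same formula handles the three unmarked triangles. Take the $m_i$ proportional to the side lengths, namely $(1,1,1)$, $(1,1,\sqrt2)$ and $(1,\sqrt3,2)$, and scale so that $\sum m_is_i=\frac12$. Take all $\kappa_i=1$ and $\mu=H$. The least values of $m^2Q_J$ with $J\ne\emptyset$ are $4$, $4$ and $(1+\sqrt3)^2$, so (3) holds with $U=2$. Since $R$ is at least twice the inradius, $V\ge2$.

### 3.5. Radii and conclusion

In type $\tilde A_k$, the vertices have squared distance $k(k+2)/(24(k+1))$ from their centroid. For a facet, the mean squared distance of its vertices from its own centroid is $1-k^{-2}$ times this number. Thus $R^2\ge k/24$ in both the marked and the unmarked case.

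The simplex $0\le x_1\le\dots\le x_k\le\frac12$ has vertices $v_0,\dots,v_k$ with $|v_i-v_j|^2=|i-j|/8$. For types $\tilde B,\tilde C,\tilde D$ this gives $R^2\ge k/32$, or $R^2\ge(k-1)/32$ when marked.

Each remaining simplex has three vertices with the following squared mutual distances:

- $\frac14,\frac14,\frac12$ for $\tilde F_4$ and $\tilde E_8$;
- $\frac23,\frac23,\frac23$ for $\tilde E_6$;
- $\frac7{16},\frac7{16},\frac34$ for $\tilde E_7$.

Every wall contains at least two of the three.

We have now established (3) with the following data.

| type | unmarked: $\mu$ | $U$ | $R^2\ge$ | marked: $\mu$ | $U$ | $R^2\ge$ |
|---|---|---|---|---|---|---|
| $\tilde A_3,\tilde B_3,\tilde C_3$ | 4 | 27/8 | 3/32 | 3 | 27/16 | 1/16 |
| $\tilde A_4$ | 4 | 4.86 | 1/6 | 4 | 2.43 | 1/6 |
| $\tilde A_5$ | 4 | 81/16 | 5/24 | 4 | 27/8 | 5/24 |
| $\tilde A_k$, $k\ge6$ | $\lfloor 5(k+1)/11\rfloor+1$ | $k+1$ | $k/24$ | same | $k-1$ | $k/24$ |
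| $\tilde B_4,\tilde C_4,\tilde D_4,\tilde F_4$ | 4 | 81/16 | 1/8 | 4 | 9/4 | 1/16 |
| $\tilde B_k,\tilde C_k,\tilde D_k$, $k\ge5$ | $\lfloor 2k/3\rfloor+1$ | $k$ | $k/32$ | same | $k-1$ | $(k-1)/32$ |
| $\tilde E_6$ | 4 | 7 | 2/9 | 4 | 25/4 | 1/6 |
| $\tilde E_7$ | 5 | 7 | 3/16 | 5 | 20/3 | 7/64 |
| $\tilde E_8$ | 8 | 49/6 | 1/8 | 7 | 7 | 1/16 |

Every row satisfies (4). In both infinite families $\mu\ge4$. In the first, (4) then follows from $\mu^2\ge4(k-3)$. This is checked directly for $k\le12$, and follows from $\mu>5(k+1)/11$ for $k\ge13$. In the second, it follows from $3\mu^2\ge16(k-3)$, which holds because $\mu\ge(2k+1)/3$.

This proves Lemma 1. ∎

## 4. Proof of Proposition A

Suppose the farthest facet $o$ has an ideal vertex. Put that vertex at $\infty$ in the upper half-space model, and write the fixed interior point as $(x,t)$ with $t>0$. The vertical facets bound a product
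$$\Delta=\Delta_1\times\dots\times\Delta_q\subset\mathbb R^{n-1}.$$
Mark the wall $o$ in the factor to which it belongs. The effective dimensions satisfy $\sum k_j'\ge n-3\ge46$.

Each other facet lies on a hemisphere, with centre $z$ and radius $r$. Its coefficient $c_{ab}$ with a vertical wall $a$ is $s_a(z)/r$, where $s_a$ is signed distance. By (1), $z\in\Delta$ and every component $z_j$ is $r$-admissible.

The finitely many closed balls $B(z,r)$ cover $\Delta$, since otherwise $P$ would have infinite volume.

The hyperbolic sines of the distances from $(x,t)$ to the wall $o$ and to a hemisphere are
$$\frac{s_o(x)}t\qquad\text{and}\qquad\frac{|x-z|^2+t^2-r^2}{2rt}.$$
Since $o$ is farthest, every ball satisfies
$$|x-z|^2-2r\,s_o(x)\le r^2-t^2.\tag{7}$$

Choose $\varepsilon\in(0,1)$ such that $\varepsilon r^2/4<t^2$ for every ball. Order the factors by nondecreasing $r_{\Delta_j}$. Choose an index $l$ and numbers $u_j$ with
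$$u_j=k'_j\ \ (j<l),\qquad 0<u_l\le k_l',\qquad u_j=0\ \ (j>l),\qquad \sum u_j=27+\varepsilon .$$
Applying Lemma 1 in each factor gives a point $y\in\Delta$. Let $B(z,r)$ be a ball that covers it.

If $r>r_{\Delta_l}$, part 2 of the lemma, applied for $j\le l$, gives $|y-z|^2>r^2$. This is impossible.

So $r\le r_{\Delta_l}$. Apply part 1 for $j<l$ and part 3 for $j\ge l$:
$$\sum_j\Phi_j\ge\Bigl(\sum k_j'-\sum u_j-3\Bigr)\frac{r^2}4\ge(16-\varepsilon)\frac{r^2}4>4r^2-t^2 .$$
On the other hand, (7) and $|y-z|\le r$ give
$$\sum_j\Phi_j=|x-z|^2-2r\,s_o(x)+|y-z|^2+2r^2\le4r^2-t^2 .$$
This contradiction proves Proposition A. ∎

## 5. Proof of Proposition B

Suppose that a facet $F$, with node $o$, is compact. Vinberg's theorem does not apply directly, because $F$ need not be a Coxeter polytope. But $n-19\ge30$, so together with the face theorem it gives:

**(∗)** *Every connected elliptic subdiagram that contains $o$ and has at most $19$ nodes is of type $A_k$ or $D_5$.*

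**Lemma 2.** *Let $L$ be a connected affine subdiagram with at least six nodes, all of whose facets meet $F$. Then $L$ has an edge labelled $4$ with both ends joined to $o$.*

*Proof.* The null vector of a connected affine subdiagram represents an ideal point of $P$. Since $F$ is compact, every such subdiagram avoids $o$ and is joined to $o$. By (∗), the edges from $o$ to $L$ are simple.

Suppose $o$ has exactly one neighbour $p$ in $L$. There are three possibilities, and each contradicts (∗).

- If $p$ lies on an edge labelled $4$, then $o$ lies in a $B_3$.
- Otherwise, if $p$ has at least two neighbours in $L$, then $o$ lies in a $D_4$.
- Otherwise $p$ ends an arm of length $1,2,3$ or $5$ issuing from a branch node. Then $o$ lies in an $E_6$, $D_6$, $D_7$ or $D_9$, respectively.

So $o$ has at least two neighbours in $L$. A shortest path between two closest ones forms an induced cycle with $o$. This cycle is not affine, so it has an edge $pp'$ labelled $4$. Thus $L$ has type $\tilde B$ or $\tilde C$, and one end of this edge, say $p$, is a leaf of $L$ joined to $o$. By (∗), $p'$ is joined to $o$ as well. ∎

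### 5.1. The farthest vertex

Let $v$ be a vertex of $F$ farthest from some fixed point of $F$. That point is a positive multiple of $v+u$, where $u\in v^\perp$ and $|u|<1$. No point of $F$ is farther from it than $v$. Hence, if $(\cosh d)v+(\sinh d)\xi\in F$, with $d>0$ and $\xi$ a unit vector in $v^\perp$, then
$$(u,\xi)\ge\tanh(d/2).\tag{8}$$

Let $S\ni o$ be the diagram of $v$. Define $\omega_i\in v^\perp$ by $(\omega_i,e_j)=-\delta_{ij}$ for $i,j\in S$. The Gram matrix of the $\omega_i$ is the inverse Gram matrix of $S$.

A **block** is a nonempty set $C=K\setminus\{o\}$, where $K$ is a component of $S$. Let $\tau(C)$ be the squared norm of the projection of $u$ to the span of the $\omega_i$ with $i\in C$. These spans are mutually orthogonal, so
$$\sum_C\tau(C)<1,\qquad\sum_C|C|=n-1\ge48.\tag{9}$$

For $i\in S\setminus\{o\}$, the edge from $v$ in direction $\omega_i$ lies in $F$. It ends at a vertex with diagram $(S\setminus\{i\})\cup\{a\}$ for some facet $a$. The set of all $i$ giving the same $a$ is a **class**, denoted $I_a$.

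*Every class has at most four nodes.* Indeed, each non-elliptic subdiagram of $S\cup\{a\}$ contains $I_a\cup\{a\}$. If $|I_a|\ge5$, a minimal one would be affine with at least six nodes. Lemma 2 would then give a non-elliptic subdiagram with only three nodes, a contradiction.

We will show that $\tau(C)\ge\min(1,|C|/40)$, except for blocks of total size at most $8$. This contradicts (9).

### 5.2. Blocks contained in one class

For $a\notin S$ write $e_a=\sigma_av+w_a$, where $\sigma_a>0$ and $w_a=\sum_{j\in S}c_{aj}\omega_j$. Then
$$|w_a|^2=1+\sigma_a^2,\qquad c_{ab}=\sigma_a\sigma_b-(w_a,w_b).\tag{10}$$
For $i\in I_a$, let $\ell_i$ be the length of the corresponding edge. Let $\pi_i$ be the projection of $e_a$ to the span of the $e_j$ with $j\in S\setminus\{i\}$. Then
$$\tanh\ell_i=\frac{\sigma_a|\omega_i|}{(w_a,\omega_i)},\qquad \sinh^2\ell_i=\frac{\sigma_a^2}{1-|\pi_i|^2}.\tag{11}$$
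In particular $(w_a,\omega_i)>\sigma_a$, so $a$ has a neighbour in the component of $i$.

**Lemma 3.** *If a block $C$ lies in $I_a$ and $\sigma_a\ge\frac12$, then $\tau(C)\ge|C|/40$.*

*Proof.* By (8), $\tau(C)\ge\tanh^2(\ell_i/2)$ for $i\in C$. When $\sinh^2\ell_i$ is at least $\frac14$, $\frac38$ or $\frac12$, this exceeds $\frac2{40}$, $\frac3{40}$ or $\frac4{40}$, respectively. By (11), this settles $|C|\le2$.

Let $K$ be the component containing $C$, and let $j\in K$ be a neighbour of $a$. If $|C|=3$, choose a neighbour $j'$ of $j$ in $K$, and take $i\in C\setminus\{j,j'\}$. Then $|\pi_i|^2\ge\frac13$, which suffices.

Let $|C|=4$. It suffices to find at most three nodes of $S$ on whose span the projection of $e_a$ has squared norm at least $\frac12$. We can then choose $i\in C$ outside these nodes. Such nodes exist in each of the following cases:

- $a$ has two neighbours in $S$, or the edge $aj$ is not simple;
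- $j$ has two neighbours in $K$;
- $j$ or one of its neighbours lies on a multiple edge of $K$.

In the remaining case $j$ is a leaf and $|\omega_j|^2=4|w_a|^2>4$. As $|K|\le5$, this forces $K=H_4$. Then $|\omega_j|^2=6+2\sqrt5$, so $\sigma_a^2>1$, which again suffices. ∎

**Lemma 4.** *There are at most two facets $a$ such that $\sigma_a<\frac12$ and $I_a$ contains a block.*

*Proof.* Let $a,b$ be two such facets. By (1) and (10),
$$c_{ab}=0,\qquad 0<(w_a,w_b)=\sigma_a\sigma_b<\tfrac14,\qquad |w_a|^2<\tfrac54 .$$
The facet $b$ has no neighbour in $I_a$, since otherwise (11) would give $(w_a,w_b)>\sigma_a/2$.

Some component of $S$ contains neighbours of both $a$ and $b$; call it *shared*. Any neighbours $i$ of $a$ and $j$ of $b$ in it satisfy $(\omega_i,\omega_j)<1$.

In a connected elliptic diagram not of type $A$, all entries of the inverse Gram matrix are at least $1$. In $A_k$ they are $2i(k+1-j)/(k+1)$ for $i\le j$. So a shared component has type $A_k$ with $k\ge2$, and the neighbours of $a$ and $b$ lie strictly on opposite sides of its middle. In particular, no component is shared by three such facets.

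Suppose there are three such facets. Choose a shared component for each pair, and take in it the path between their innermost neighbours. Together with the three facets, these paths form an induced cycle with at least nine nodes. By Lemma 2, it has an edge that is not simple.

Say this edge joins $a$ to a component $A_k$ shared with $b$, and has coefficient $c$. Counting also the other shared component of $a$, we get
$$\frac14>(w_a,w_b)\ge\frac c{k+1},\qquad \frac54>|w_a|^2\ge\frac{2k}{k+1}c^2+\frac13 .$$
If $c\ge\cos(\pi/5)$, the first inequality fails for $k=2$ and the second fails for $k\ge3$. So every non-simple edge of the cycle has label $4$.

The two shared components now contribute at least $1$ to $|w_a|^2$. A third component adjacent to $a$ would contribute at least $\frac14$, so there is none. The block in $I_a$ therefore lies in one of the two shared components, say $K$.

The other facet sharing $K$ has no neighbour in that block. Hence $o\in K$, $|K|\le5$, and $o$ lies on the cycle. Follow the cycle from $o$ through $K$ towards $a$, stopping after the first edge labelled $4$. This gives a diagram $B_q$ containing $o$ with $q\le7$, contrary to (∗). ∎

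By Lemma 4, the blocks that lie in one class and are not covered by Lemma 3 have total size at most $8$.

### 5.3. Blocks meeting several classes

Put $g(\theta)=\sqrt{(1-\sin\theta)/(1+\sin\theta)}$.

**Lemma 5.** *Let $i,j$ lie in different classes, and let $\theta<\pi/2$ be the angle between $\omega_i$ and $\omega_j$. The cone they span contains a unit vector $\xi$ with $(u,\xi)\ge\sqrt{g(\theta)}$.*

*Proof.* The two edges span a compact acute-angled polygon with at least four sides. Work in its plane. Let $f_1$ be the outward unit normal of a side through $v$, and let $f$ be that of a side not adjacent to it. Then $c=-(f,f_1)>1$.

The vector $f_1+cf$ has square $1-c^2$ and nonpositive product with every side normal. It therefore represents a point $p$ of the polygon.

Put $N=1/\sin^2\theta$. As in (10), $(v,f)^2\ge c^2N-1$. Hence $d=d(v,p)$ satisfies
$$\cosh^2d\ge\frac{c^2(c^2N-1)}{c^2-1}=2N-1+N(c^2-1)+\frac{N-1}{c^2-1}\ge\bigl(\sqrt N+\sqrt{N-1}\bigr)^2 .$$
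Thus $\cosh d\ge\cot(\theta/2)$, which means $\tanh^2(d/2)\ge g(\theta)$. Now apply (8). ∎

**Lemma 6.** *If a block $C$ meets at least two classes, then $\tau(C)\ge\min(1,|C|/40)$.*

*Proof.* Let $K$ be its component, and let $k=|K|$.

*Small blocks.* Suppose $|C|\le10$. If two adjacent nodes lie in different classes, then $\cos\theta\ge\frac12$. Lemma 5 gives $\tau(C)\ge2-\sqrt3>10/40$.

Otherwise two neighbours of $o$ lie in different classes. For these $\cos\theta\ge\frac13$, so $\tau(C)\ge3-2\sqrt2>6/40$. This suffices unless $|C|\ge7$. In that case each branch at $o$ has at most four nodes, and (∗) shows that $K$ has type $A$ with at least three nodes on either side of $o$. Then $\cos\theta\ge\frac35$, and $\tau(C)\ge\frac13$.

*Large blocks.* Now $k\ge11$, so $K$ has type $A$, $B$ or $D$. Number its nodes along the chain, with any fork or multiple edge last. For $i\le j$,
$$\cos^2\angle(\omega_i,\omega_j)=y_i/y_j.$$
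Here $y_i=i/(k+1-i)$ in type $A$. In types $B$ and $D$ we have $y_i=i$, and we use only nodes up to $k-2$.

Call $i$ a *cut* if $i$ and $i+1$ lie in different classes. Any five consecutive nodes avoiding $o$ contain such a pair. Put $g_i=g(\theta_i)$, where $\sin^2\theta_i=1-y_i/y_{i+1}$. A cut gives
$$\tau(C)\ge g_i.\tag{12}$$

For cuts $i<j$, the vectors $\xi,\xi'$ of Lemma 5 satisfy $(\xi,\xi')\le\sqrt{y_{i+1}/y_j}$. Indeed, the cosine formula factors $(\xi,\xi')$ as the product of the cosines of the angles from $\xi$ to $\omega_{i+1}$, from $\omega_{i+1}$ to $\omega_j$, and from $\omega_j$ to $\xi'$. Testing $u$ against $\xi+\xi'$ gives
$$\tau(C)\ge\frac{(\sqrt{g_i}+\sqrt{g_j})^2}{2+2\sqrt{y_{i+1}/y_j}}.\tag{13}$$

*Types $B$ and $D$.* Here $g_i=(\sqrt{i+1}-1)/\sqrt i$. By (∗), $o$ is not among the last seven nodes, so there is a cut $j\ge k-6$. For $k\le32$ we use (12) at this cut.

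For $k\ge33$, one of $\{2,\dots,6\}$ and $\{7,\dots,11\}$ avoids $o$. So there is also a cut $i\in[2,10]$, and we use (13). Both bounds increase with $j$. Evaluating them gives the table below; in its last three columns the least value occurs at $i=10$.

| $k\ge$ | 11 | 26 | 33 | 39 | 40 |
|---|---|---|---|---|---|
| $\tau(C)\ge$ | 0.64 | 0.80 | 0.95 | 0.99 | 1.003 |

*Type $A$.* Put $h=k+1$, so that $\sin^2\theta_i=h/((i+1)(h-i))$. By symmetry, assume that $o$ is not a node smaller than $h/2$. The last five nodes smaller than $h/2$ give a cut with
$$\sin^2\theta_i\le\frac{4h}{(h-8)(h+10)}.$$
For $k\le25$ we use (12) at this cut.

For $k\ge26$ there are cuts $i\in[4,7]$ and $j=k-i'$ with $i'\in[4,12]$. Since $g_j=g_{i'}$ and $1/y_j=y_{i'+1}$, the AM–GM and Cauchy–Schwarz inequalities turn (13) into
$$\tau(C)\ge\sqrt{b_ib_{i'}},\qquad b_i=2g_i\Bigl(1-\frac{i+1}h\Bigr).$$
Each $b_i$ increases with $h$. For $h=27,33,38,41$, the minimum of $b_i$ on $[4,7]$ exceeds $0.909,\ 0.993,\ 1.039,\ 1.053$, respectively. Its minimum on $[4,12]$ exceeds $0.701,\ 0.843,\ 0.928,\ 0.969$. Thus:

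| $k\ge$ | 11 | 16 | 23 | 26 | 32 | 37 | 40 |
|---|---|---|---|---|---|---|---|
| $\tau(C)\ge$ | 0.38 | 0.55 | 0.63 | 0.79 | 0.91 | 0.98 | 1.01 |

Both tables give $\tau(C)\ge\min(1,k/40)$, and $k\ge|C|$. ∎

By Lemmas 3, 4 and 6, blocks of total size at least $40$ satisfy $\tau(C)\ge\min(1,|C|/40)$. Therefore $\sum_C\tau(C)\ge1$, contradicting (9). This proves Proposition B, and with it the Theorem. ∎
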